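\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\M{{\mathbb M}}
\newcommand\cS{{\mathcal S}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cR{{\mathcal R}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\ii{{\rm i}}
\newcommand\ssm{\smallsetminus}
\newcommand\df[1]{\textbf{\textit{#1}}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title{\bf Cubic Polynomials with a Periodic Critical Point:\\
Irrational Rays and Parabolic Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bonifant and Milnor showed that the rational parameter rays land in the curve $\cS_p$ of cubic polynomials with a marked critical point of period $p$. We extend their theorem in two directions, for every $p$. First, a ray of arbitrary angle lands, and its impression is one point, unless the impression consists of infinitely renormalizable maps which straighten into non-trivial fibers of the Mandelbrot set. We deduce that the connectedness locus of $\cS_p$ is locally connected if and only if the Mandelbrot set is. Second, we determine exactly which rational rays land at each parabolic map. There are at most four, and the Edge Monotonicity Conjecture of Bonifant and Milnor holds in full.
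\end{abstract}

\noindent{\bf Keywords:} cubic polynomials, parameter rays, escape regions, local connectivity, parabolic maps, orbit portraits.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020):} 37F10, 37F20, 37F46.

\section{Introduction}

Fix $p\ge 1$, and consider the polynomials
$$F(z)=z^3-3a^2z+2a^3+v$$
for which the critical point $a$ has exact period $p$. They form Milnor's smooth affine curve $\cS_p$ (see \cite{M1}). Those with connected Julia set form a compact set $\cC_p$. Its complement is a finite union of \df{escape regions}, each foliated by \df{parameter rays} (see \cite{BKM}). The Landing Theorem of Bonifant and Milnor \cite[\S2]{BM} says that each ray of rational angle lands at a parabolic map or at a Misiurewicz map. (Compare Arfeux and Kiwi \cite[\S5]{AK}.) This paper takes up two questions which that theorem leaves open. Do the other rays land? Which rays land at a given parabolic map?

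Section~\ref{s-rays} states the answers. By Theorem~\ref{T-land}, every ray lands, except possibly when it accumulates only on certain infinitely renormalizable maps. No such maps exist if the Mandelbrot set $\M$ is locally connected. In fact $\cC_p$ is locally connected if and only if $\M$ is (Corollary~\ref{C-lc}). Theorem~\ref{T-para} lists the rational rays at a parabolic map, and proves the Edge Monotonicity Conjecture of \cite[\S3]{BM}.

Sections~\ref{s-walls} and~\ref{s-circle} treat parabolic maps. It was known that at least one ray lands at each of them, and that the dynamic ray of the same angle lands at the root of the Fatou component of $2a$ (see \cite{AK} and \cite{BM}). As in the quadratic work of Milnor \cite{M3} and Schleicher \cite{S1}, we follow the orbit portrait around the parameter. A residue computation replaces the theory of parabolic implosion.

Sections~\ref{s-puzzle} and~\ref{s-renorm} treat arbitrary angles. For $p=1$, where the curve is a plane, local connectivity was studied with parapuzzles by Faught \cite{Fa} and Roesch \cite{R}. For general $p$ the closest result is due to X.~Wang \cite{W}, who proved that the bounded hyperbolic components are Jordan domains. The escape regions are the unbounded ones. We borrow from Wang the type of puzzle, and the idea of using rigidity in place of parapuzzles. The rigidity theorem we use is that of Kozlovski and van Strien \cite{KS}.

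Appendix~\ref{a-trans} proves the transversality statement needed in Section~\ref{s-circle}.

\section{Rays, Impressions and Edges}\label{s-rays}

We call the points $a_j=F^j(a)$ the \df{marked points}, and write $v'=F(-a)=F(2a)$ for the free critical value. Let ${\bf g}_F$ be the Green's function, whose values we call potentials, and let $G=G(F)={\bf g}_F(-a)$. If ${\mathfrak B}_F$ is the B\"ottcher coordinate, then
$$\psi_F(\zeta)={\mathfrak B}_F^{-1}(e^\zeta)\qquad({\rm Re}\,\zeta>G)$$
satisfies $\psi_F(3\zeta)=F(\psi_F(\zeta))$, and is injective on each disk of radius at most $\pi$. The dynamic ray $\cR_F(t)$ is the curve $g\mapsto\psi_F(g+2\pi\ii t)$, continued downward as a gradient line. It \df{crashes} if it reaches a critical point of ${\bf g}_F$.

Let $F$ belong to an escape region $\cE$. The angle $\theta=\theta(F)$ of the ray through $2a$ is the \df{co-critical angle}, and
\begin{equation}\label{E-orbit}
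F^j(-a)=\psi_F\big(3^j(G+2\pi\ii\theta)\big)\qquad\text{for } j\ge1 .
\end{equation}
The rays of angle $\theta\pm1/3$ crash at $-a$. Together with $-a$ they form the \df{wall} $\Gamma_F$, which separates the two lobes of $\{{\bf g}_F<G\}$. The \df{kneading invariant} records which marked points lie on the same side of the wall as $a$. It depends only on $\cE$.

The function $e^{G+2\pi\ii\theta}$ is a power of a conformal isomorphism $\Phi:\cE\to\C\ssm\overline\D$. A parameter ray is a set $\{\arg\Phi=2\pi\phi\}$, and the co-critical angle is constant on it. Its \df{impression} is the continuum
$$X=\bigcap_{\epsilon>0}\overline{N_\epsilon}\subset\partial\cE,\qquad\text{where}\quad N_\epsilon=\{F\in\cE:\ |\Phi(F)-e^{2\pi\ii\phi}|<\epsilon\}.$$
An angle $\theta$ has \df{co-period} $q$ if one of $\theta\pm1/3$ has period $q$ under tripling. The finitely many parameter rays whose co-critical angle has co-period $q$ are the \df{edges} of the period $q$ tessellation. We use the following two known facts.

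\begin{itemize}
\item[{\bf(L)}] Each such edge lands at a parabolic map whose cycle of parabolic basins has period $q$. A rational ray which is not co-periodic lands at a Misiurewicz map, that is, a map for which $-a$ is eventually periodic repelling. Both kinds of map form countable sets. (See \cite[\S2]{BM}.)
\item[{\bf(S)}] A dynamic ray of period $q$ can crash only if $F$ lies on such an edge. If it does not crash, it lands at a fixed point of $F^q$ which is repelling or has multiplier one. In the repelling case, the ray and its landing point move holomorphically under small changes of $F$. (See \cite{DH1}, \cite[\S18]{M2}.)
\end{itemize}

\begin{definition}[\bf Exceptional Maps]
A \df{separation line} for $\M$ consists of two rational parameter rays which either land together, or land on the boundary of one hyperbolic component and are joined through it. The \df{fiber} of $c\in\M$ is the set of points of $\M$ which no such line separates from $c$. It is \df{trivial} if it equals $\{c\}$. We call $F\in\cC_p$ \df{exceptional} if some iterate of $F$ has a quadratic-like restriction with critical value $v'$ which is hybrid equivalent to $z^2+c$, for some $c\in\M$ with non-trivial fiber.
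\end{definition}

By Yoccoz's theorem, such a $c$ is infinitely renormalizable (see \cite{Hu}, \cite{S2}). All fibers are trivial if and only if $\M$ is locally connected \cite[Cor.~3.6]{S2}.

\begin{theo}[\bf General Landing Theorem]\label{T-land}
If the impression of a parameter ray in $\cS_p$ contains a map which is not exceptional, then it consists of this map alone, and the ray lands there. In particular, every non-exceptional boundary point of an escape region is the landing point of a ray in that region.
\end{theo}

\begin{coro}[\bf Local Connectivity]\label{C-lc}
For each $p\ge1$ the following are equivalent.
\begin{itemize}
\item[{\rm(a)}] $\M$ is locally connected.
\item[{\rm(b)}] For every escape region of $\cS_p$, the map $\Phi^{-1}$ extends continuously to the unit circle. {\rm(}In particular every parameter ray lands.{\rm)}
\item[{\rm(c)}] $\cC_p$ is locally connected.
\end{itemize}
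\end{coro}

We do not prove (a). For work on that conjecture see \cite{Du} and \cite{DR}.

\begin{definition}[\bf The Rays of a Parabolic Map]\label{D-para}
Let $F_0\in\cS_p$ have a parabolic cycle of period $k$ whose multiplier is a primitive $r$-th root of unity, and put $q=kr$. There is a single cycle of parabolic basins $U_j=F_0^j(U_0)$. It has period $q$, and we take $-a\in U_0$. Let $z_j$ be the parabolic point on $\partial U_j$. The point $z_1$ has three preimages: the point $z_0$, a second point $\widehat z\in\partial U_0$, and the \df{root} $z^*$ of the Fatou component of $2a$.

Starting from $U_0$ and turning counterclockwise, list the angles of the dynamic rays landing at $z_0$ as $t_1,\dots,t_n$. All have period $q$. Exactly $r$ of the basins $U_j$ meet at $z_0$, and between consecutive ones there is a \df{block} of $m\ge1$ rays, so that $n=mr$ (see \cite[Thm.~18.13]{M2}). Let $\theta_i$ be the angle of the ray landing at $z^*$ with $3\theta_i=3t_i$.
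\end{definition}

Consider an edge with co-critical angle $\theta$, and let $t$ be the periodic one of $\theta\pm1/3$. Call $t$ \df{solitary} for $F$ if no other ray of period $q$ lands together with $\cR_F(t)$. In the terminology of \cite{BM}, the edge is \df{inactive}, \df{primary} or \df{secondary} according as $t$ is solitary on both sides of it, on just one side, or on neither.

\begin{theo}[\bf Parabolic Vertex Theorem]\label{T-para}
Let $F_0$ be as in Definition~{\rm\ref{D-para}}.
\begin{itemize}
\item[{\rm(1)}] The rational parameter rays landing at $F_0$, in counterclockwise order, have co-critical angles
$$\theta_1,\dots,\theta_m\quad\text{if } r=1,\qquad\qquad
\theta_1,\dots,\theta_m,\ \theta_{n-m+1},\dots,\theta_n\quad\text{if } r>1,$$
with exactly one ray for each angle. Their number is $1$, $2$ or $3$ if $r=1$, and is $2$ or $4$ if $r>1$.
\item[{\rm(2)}] $F_0$ is the root of exactly one hyperbolic component $H$ in which $-a$ is attracted to a second cycle, of period $q$. It lies between the edges $\theta_n$ and $\theta_1$.
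\item[{\rm(3)}] If $n=1$, the single edge is inactive. Otherwise the edges $\theta_1$ and $\theta_n$ are primary, and all the others are secondary.
\item[{\rm(4)}] A primary and a secondary edge at $F_0$ have different kneading invariants, and therefore lie in different escape regions.
\end{itemize}
\end{theo}

The bound of four, together with (3) and (4), is the Edge Monotonicity Conjecture. (The inactive and primary cases of (3) appear in the Edge Theorem of \cite{BM}.) The theorem makes no assertion about irrational rays. For the local picture at a Misiurewicz map, see Bonifant and Young \cite{BY}.

\section{Sectors and Walls}\label{s-walls}

In this section and the next, $F_0$ is as in Definition~\ref{D-para}. We write $f=F^q$ and $f_0=F_0^q$. The fixed point $z_0$ of $f_0$ has multiplicity $r+1$. For $F$ near $F_0$, the $r+1$ fixed points of $f$ near $z_0$ will be called the \df{cluster}. Each $U_j$ is a Jordan domain, and $z_j$ is the only fixed point of $f_0$ in its closure (see \cite{RY} and \cite[App.~A]{BM}). Every other bounded periodic Fatou component of $F_0$ contains a marked point.

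The rays landing at $z_j$ cut the plane into open \df{sectors} based at $z_j$. The \df{length} of a sector is that of its arc of angles. Exactly $r$ of the sectors at $z_j$ contain a basin $U_i$ with $z_i=z_j$. The remaining $(m-1)r$ will be called \df{side sectors}.

\begin{lem}\label{L-sector}
{\rm(a)} If $(m-1)r\ge2$, then every side sector contains a marked point.
{\rm(b)} In all cases $(m-2)r\le1$.
\end{lem}

Part (b) is a special case of a theorem of Kiwi \cite{K}, whose method of shortest sectors we follow.

\begin{proof}
Near $z_j$, the map $F_0$ carries side sectors at $z_j$ to side sectors at $z_{j+1}$. This arranges them in $m-1$ cycles, each with $r$ members at every $z_j$. We make three observations.

(i) If a sector $S$ contains no critical value, then $F_0$ maps the preceding sector bijectively onto $S$, so the preceding sector is three times shorter.

(ii) If a sector $S$ based at $z$ contains another point $z'$ of the parabolic cycle, then every sector at $z'$, except the one containing $z$, lies in $S$ and is strictly shorter.

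(iii) A side sector which contains $v'$ contains $U_1$. Hence it is not based at $z_1$, and so it contains $z_1$.

If (a) fails, let $S$ be a shortest side sector without marked points. Then $v\notin S$. Also $v'\notin S$, by (ii) and (iii), since there are at least two side sectors at $z_1$. By (i), the preceding sector is shorter and has no marked points, a contradiction.

For (b) we may assume that $m\ge3$. A shortest side sector $S_1$ contains a critical value by (i). As before this cannot be $v'$, so $v\in S_1$. Let $S_2$ be a shortest sector in the other $m-2$ cycles. It too contains a critical value. If $v'\in S_2$, then $z_1\in S_2$. If $v\in S_2$, then $S_1$ and $S_2$ have different base points, and $S_2$ contains the base point of $S_1$, since otherwise $S_2$ would be a shorter sector inside $S_1$. Thus $S_2$ contains some $z_j$. By (ii), these $m-2$ cycles have at most one sector at $z_j$. That is, $(m-2)r\le1$.
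\end{proof}

For a fixed point $y$ of $f_0$, let $B(y)$ be the union of $\{y\}$ with all the $U_j$ for which $z_j=y$. In the next three lemmas $F$ tends to $F_0$ along a sequence, and we pass freely to subsequences. (For limits of rays when the Julia sets are connected, compare Petersen and Zakeri \cite{PZ}.)

\begin{lem}[\bf Limits of Periodic Rays]\label{L-limit}
Let $t$ have period $q$, and let $g=g(F)>0$ satisfy $g\ge2G(F)$.
\begin{itemize}
\item[{\rm(a)}] If $g\to0$, then a subsequence of the maps $\varphi_F(\zeta)=\psi_F(g\zeta+2\pi\ii t)$ converges locally uniformly on ${\rm Re}\,\zeta>1/2$. The limit is either a constant fixed by $f_0$, or a map into some $U_j$.
\item[{\rm(b)}] Every finite limit of points $\psi_F(g+2\pi\ii t)$ lies in $\cR_{F_0}(t)\cup B(y)$, where $y$ is the landing point of $\cR_{F_0}(t)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The Green's function is jointly continuous, so the $\varphi_F$ are locally bounded and any limit $\varphi$ takes values in the filled Julia set of $F_0$. Moreover $\varphi(3^q\zeta)=f_0(\varphi(\zeta))$. Thus a constant limit is a fixed point. A non-constant limit has open connected image, which lies in an $f_0$-invariant bounded Fatou component. This component is not attracting, since compact subsets of an attracting basin do not escape under nearby maps. So it is some $U_j$.

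(b) We may assume that the closures of the arcs $\{\psi_F(g+2\pi\ii t):g>2G\}$ converge to a continuum $L$ in the Riemann sphere. By (a), $L$ is covered by $\cR_{F_0}(t)\cup\{\infty\}\cup B(y)$ and the finitely many sets $B(y')$ with $y'\ne y$. These sets are disjoint. Each meets $L$ in a closed set, since $L$ can meet $\partial U_j$ only in a fixed point, hence only in $z_j$. So $L$ lies in the first of them.
\end{proof}

Now let $E$ be a rational ray landing at $F_0$. By (L), its co-critical angle $\theta$ has co-period $q$. Write $\{\theta\pm1/3\}=\{t,\widehat t\,\}$ with $t$ periodic. For $F\in E$, let $\gamma$ and $\widehat\gamma$ be the halves of the wall of angles $t$ and $\widehat t$, parametrized by the potential $g\ge G$. Then
$$\gamma(G)=\widehat\gamma(G)=-a,\qquad F\circ\gamma=F\circ\widehat\gamma,\qquad f(\gamma(g))=\gamma(3^qg).$$

\begin{lem}[\bf Limits of Walls]\label{L-wall}
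Let $F\to F_0$ along $E$.
\begin{itemize}
\item[{\rm(a)}] We have $t=t_e$ and $\theta=\theta_e$ for some index $e$.
\item[{\rm(b)}] All finite limit points of $\gamma$ lie in $\cR_{F_0}(t)\cup B(z_0)$.
\item[{\rm(c)}] All finite limit points of $\widehat\gamma$, and in particular the ray $\cR_{F_0}(\widehat t\,)$, lie in the sector at $z_0$ which contains $U_0$. None of them is fixed by $f_0$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma~\ref{L-limit} to the angle $3t$ with $g=3G$, so that $\varphi_F(1)=v'$. Since $v'$ tends to a point of $U_1$, the ray $\cR_{F_0}(3t)$ lands at $z_1$. Hence the periodic ray $\cR_{F_0}(t)$ lands at $z_0$, and $t=t_e$ for some $e$. Furthermore the limit of the $\varphi_F$ takes values in $U_1$. Taking preimages, we see that
\begin{equation}\label{E-start}
\gamma[G,3^qG]\ \text{ and }\ \widehat\gamma[G,3^qG]\ \text{ stay in a compact subset of } U_0 .
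\end{equation}
Together with Lemma~\ref{L-limit} for the angle $t$, this gives (b).

Let $\widehat L\subset\C$ be a Hausdorff limit of the curves $\widehat\gamma$. It is connected and contains $-a$. Its escaping part is $\cR_{F_0}(\widehat t\,)$, and the rest lies in $F_0^{-1}(B(z_1))$. We claim that $z_0\notin\widehat L$. If $\widehat\gamma(g)\to z_0$, then $F(\gamma(g))\to z_1$, so $\gamma(g)\to z_0$ by (b). Since $F$ is injective near $z_0$, this forces $\gamma(g)=\widehat\gamma(g)=-a$, which is absurd. Thus $\widehat L$ misses $z_0$ and the periodic rays landing there. As $z_0$ is the only periodic point in $F_0^{-1}(B(z_1))$, this proves (c).

Finally, $\widehat L$ meets the Julia set at most in $\widehat z$ and $z^*$. No Fatou component in $F_0^{-1}(B(z_1))$ has both points on its boundary, since $F_0$ is injective on the closure of each one other than $U_0$. As in Lemma~\ref{L-limit}(b), $\widehat L$ therefore splits into two closed sets, attached to $\widehat z$ and to $z^*$. The first contains $-a$, so the second is empty. Hence $\cR_{F_0}(\widehat t\,)$ lands at $\widehat z$. The remaining preimage $\cR_{F_0}(\theta)$ of $\cR_{F_0}(3t)$ lands at $z^*$, so $\theta=\theta_e$.
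\end{proof}

Orient the wall inward along $\widehat\gamma$ and outward along $\gamma$. The angles in the counterclockwise arc $(t,\widehat t\,)$ are then on its left.

\begin{lem}[\bf Residue Lemma]\label{L-res}
For $F\in E$, let $N$ be the least integer with $3^{qN}G\ge1$. As $F\to F_0$, we have $N\to\infty$ and
$$\sum_y\frac1{f'(y)-1}=\frac{N}{2\pi\ii}\,\big(1+o(1)\big),$$
where $y$ runs over the points of the cluster to the left of $\Gamma_F$.
\end{lem}

\begin{proof}
The form $\omega=dz/(f(z)-z)$ is regular at infinity and has residue $1/(f'(y)-1)$ at each fixed point $y$. By Lemma~\ref{L-wall}, the wall avoids a fixed small disk about each fixed point of $f_0$ other than $z_0$. The total residue in each such disk is bounded. So it suffices to show that $\int_{\Gamma_F}\omega=N(1+o(1))$.

The part of the wall above potential $3^{qN}G$ contributes $O(1)$. For $0\le j<N$, let $I_j$ be the integral over the two arcs of the wall with potential between $g=3^{qj}G$ and $3^qg$. Put $x=f^j(-a)=\gamma(g)$. We claim that $I_j$ is bounded, and tends to $1$ if $x\to z_0$. It is enough to check this along subsequences, with $j$ depending on $F$.

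Boundedness is clear if $g$ stays away from zero, and follows from (\ref{E-start}) if $j=0$. Otherwise Lemma~\ref{L-limit}(a) applies. If the limit there takes values in a basin, then each of the two arcs stays in a compact subset of a simply connected Fatou component which contains no fixed point, so $I_j$ is bounded.

If the limit is constant, it equals $z_0$. The arc of $\widehat\gamma$ then shrinks to a point which is not fixed, and contributes $o(1)$. The arc of $\gamma$ is $\varphi_F[1,3^q]$, and joins $x$ to $f(x)$. Since $\varphi_F$ is univalent on a fixed disk containing $[1,3^q]$, Koebe's theorem bounds the length of this arc by a constant times $|f(x)-x|$. As $f'\to1$ on the arc, it follows that
$$f(z)-z=\big(f(x)-x\big)\big(1+o(1)\big)$$
along it. Hence its contribution tends to $1$, which proves the claim.

Any limit of the measures $N^{-1}\sum_{j<N}\delta_{f^j(-a)}$ is an $f_0$-invariant probability measure on $\cR_{F_0}(t)\cup B(z_0)$. The only recurrent point of this set is $z_0$, so the limit is $\delta_{z_0}$. Therefore $N^{-1}\sum I_j\to1$.
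\end{proof}

\section{Circling a Parabolic Vertex}\label{s-circle}

Choose a small topological disk $D$ about $F_0$ in which the edges landing at $F_0$ are radii, and which meets no other edge of co-period $q$. Let $\widetilde D$ be the set of pairs $(F,w)$, where $F\in D$ and $w$ is a fixed point of $F^k$ near $z_0$.

If $r>1$, then $\widetilde D$ is a copy of $D$, and $f'(w)-1$ is a local coordinate by Lemma~\ref{L-trans}. If $r=1$, the same lemma gives
$$f(z)-z=b_1\tau+b_2(z-z_0)^2+\cdots\qquad\text{with } b_1b_2\ne0,$$
where $\tau$ is a local coordinate on $D$. In this case $\widetilde D$ is a double cover of $D$ branched at $F_0$, with local coordinate $w-z_0$, and again $f'(w)-1\sim2b_2(w-z_0)$ is a local coordinate.

Thus, for $F\ne F_0$, the cluster consists of $w$ together with a cycle $\bf x$ of $r$ other points under $F^k$, and all fixed points of $f$ are simple. Let $1+\Lambda$ be the value of $f'$ on $\bf x$. The total residue $1/(f'(w)-1)+r/\Lambda$ of the cluster is bounded, so
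\begin{equation}\label{E-coord}
\Lambda\sim-r\big(f'(w)-1\big)\quad\text{is also a local coordinate on }\widetilde D .
\end{equation}
The set $|1+\Lambda|<1$, where $\bf x$ is attracting, projects into a single hyperbolic component $H$. (If $r=1$, the set where $w$ is attracting has the same projection.) This is the unique component in Theorem~\ref{T-para}(2).

The lifted edges cut the punctured disk $\widetilde D\ssm\{(F_0,z_0)\}$ into \df{local faces}.

\begin{lem}\label{L-face}
Throughout each local face, every ray $\cR_F(t_i)$ lands at a repelling point of the cluster, which varies continuously. No other ray of period $q$ lands in the cluster.
\end{lem}

(Compare the stability theorem in \cite[App.~A]{BM}.)

\begin{proof}
We first show that each local face contains maps of $\cC_p$ arbitrarily close to $F_0$. If there are no edges, take maps in $H$. Otherwise, suppose that the statement fails for some face. Then every small arc crossing this face counterclockwise lies in one escape region. It leaves one edge in the direction of increasing angle, and arrives at an edge in the direction of increasing angle. So it crosses all rays in a fixed interval of angles. These rays all accumulate at $F_0$, although by (L) some of them land at Misiurewicz maps. This is a contradiction.

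By (S), the landing point of each ray of period $q$ is repelling and continuous on the face. So it lies in the cluster everywhere on the face or nowhere. Let $F\to F_0$ within the face and within $\cC_p$, so that $G=0$. By Lemma~\ref{L-limit}(b), the landing point tends to the landing point for $F_0$. This is $z_0$ precisely for the angles $t_i$.
\end{proof}

For $1\le h\le m$, the $r$ angles $t_i$ with $i\equiv h \pmod m$ form one cycle under $F^k$, which we call \df{class} $h$. In a local face, either all rays of a class land at $w$, or they land one at each point of $\bf x$. The \df{state} of the face is the set of classes which land on $\bf x$.

\begin{lem}[\bf Crossing an Edge]\label{L-cross}
Each lifted edge has one of the following two types, for some $1\le h\le m$. The change of state refers to a counterclockwise crossing.
$$\begin{array}{cccc}
\text{type}&\text{co-critical angle}&\text{change of state}&\text{limit of }\arg\Lambda\\[2pt]
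(+,h)&\theta_h&\{1,\dots,h-1\}\to\{1,\dots,h\}&-\pi/2\\
(-,h)&\theta_{n-m+h}&\{h,\dots,m\}\to\{h+1,\dots,m\}&+\pi/2
\end{array}$$
On both sides of the edge, two rays which land on $\bf x$ land together if and only if they belong to the same block.
\end{lem}

\begin{proof}
Let the edge have $t=t_e$, in class $h$. Take a map on the edge, and two nearby maps $F^-$ and $F^+$ with slightly smaller and slightly larger co-critical angle. A counterclockwise crossing goes from $F^-$ to $F^+$. The wall moves continuously and consists of escaping points, so each point of the cluster keeps its side.

For $F^\pm$, the rays $t_i$ are disjoint from the wall. By Lemma~\ref{L-wall}(c), the angle $\widehat t$ lies between $t_n$ and $t_1$. Hence the ray $t_i$ is on the right if $i<e$, and on the left if $i>e$. The ray $t_e$ is on the left for $F^-$ and on the right for $F^+$.

Class $h$ cannot land at $w$ for both maps, since $t_e$ changes sides. It cannot land on $\bf x$ for both, since the number of points of $\bf x$ on the left would then change. So there are two cases.

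Suppose that class $h$ lands at $w$ for $F^-$. Then $w$ is on the left, and for $F^-$ so is the whole class. Hence $e=h$. Looking at $F^+$, we see that exactly one point of $\bf x$ is on the right. All rays $t_i$ on the right must land at this point. A class $h'>h$ has no ray on the right, so it lands at $w$. This gives the change of state $(+,h)$, and applying $F^k$ gives the statement about blocks. Since the total residue of the cluster is bounded, the sum in Lemma~\ref{L-res} is $-1/\Lambda+O(1)$. Thus $\Lambda\sim-2\pi\ii/N$ along the edge.

If instead class $h$ lands at $w$ for $F^+$, the same argument applies with left and right exchanged. We get $e=n-m+h$ and the change of state $(-,h)$. Just one point of the cluster is on the left, and it belongs to $\bf x$. Thus $\Lambda\sim2\pi\ii/N$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T-para}]
There is at least one edge. Otherwise, by Lemma~\ref{L-face}, either $w$ or $\bf x$ would be repelling on the whole punctured disk, contrary to (\ref{E-coord}).

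The $2m$ types in Lemma~\ref{L-cross} start from $2m$ different states. So the type of each edge determines that of the next. Going once around $\widetilde D$, we must meet the sequence
$$(+,1),\dots,(+,m),\ (-,1),\dots,(-,m)$$
some whole number of times. The edges are disjoint arcs. Those of type $+$ are all tangent to one half-line, and those of type $-$ to the opposite half-line. Hence the edges of type $+$ are consecutive, and the sequence occurs exactly once.

If $r>1$, this is the list in (1). If $r=1$, the edges $(\pm,h)$ are the two lifts of a single edge with angle $\theta_h$. By Lemma~\ref{L-sector}(b), we have $m\le3$, and $m\le2$ when $r>1$. This proves (1).

Where $\bf x$ is attracting, the state is empty. The only face with empty state lies between $(-,m)$ and $(+,1)$. This completes (2).

By Lemmas~\ref{L-face} and~\ref{L-cross}, the angle $t_e$ is solitary just after the edge $\theta_e$ if and only if $e=1$, and just before it if and only if $e=n$. This proves (3).

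For (4), suppose that there is a secondary edge. Then $m=3$, or $m=2$ and $r>1$. So $(m-1)r\ge2$, and the sectors $S$ between $t_1,t_2$ and $S'$ between $t_{n-1},t_n$ are distinct side sectors at $z_0$. By Lemma~\ref{L-sector}(a), they contain marked points $a_j$ and $a_{j'}$. Join each point to infinity by a path within its sector which ends along a dynamic ray. By Lemma~\ref{L-wall}, both paths avoid $\Gamma_F$ when $F$ is near $F_0$ on the edge $\theta_e$. Hence $a_j$ is on the right of the wall if and only if $e\ge2$, while $a_{j'}$ is on the right if and only if $e=n$. So the wall separates these two marked points for a secondary edge, but not for a primary edge. The kneading invariants are therefore different.
\end{proof}

\begin{rem}[\bf Orbit Portraits]
The list of states gives the period $q$ orbit portrait in every face at $F_0$. In the face containing $H$ it equals the portrait of $F_0$, and in the other faces it is strictly smaller. We also obtain the conditions on grand orbits which are observed and then assumed in \cite[\S4]{BM}. At a vertex with three edges, the three periodic angles belong to three different cycles. At a vertex with four edges they belong to two cycles, which alternate.
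\end{rem}

\section{Puzzles and Rigidity}\label{s-puzzle}

We turn to Theorem~\ref{T-land}. Fix a parameter ray in an escape region $\cE$, with co-critical angle $\theta$ and impression $X$. Now $F_0$ denotes any map in $X$. For maps in $\partial\cE$, the Julia set is connected and $-a$ lies in no attracting basin.

Let $A_j$ be the Fatou component of $F_0$ containing $a_j$. In suitable coordinates $A_j\cong\D$, the map is $z\mapsto z^2$ on $A_0$ and the identity on the other components. The $A_j$ are Jordan domains \cite{RY}, and two of them can touch only at a fixed point of $F_0^p$ (see \cite[\S3]{W}). So an internal angle of period $\ell\ge2$ under doubling gives a cycle of $p\ell$ internal rays with distinct landing points. Avoiding finitely many cycles, we can arrange that
\begin{itemize}
\item these landing points are repelling, and are not in the orbit of $-a$;
\item no external ray landing at them has an angle of the form $3^j\theta$.
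\end{itemize}
Choose one cycle of external rays landing at these points. Since $F_0^{p\ell}$ fixes the internal rays and preserves cyclic order, this cycle has just one ray at each point. An internal ray together with its landing point and this external ray will be called a \df{spoke}. The spokes are disjoint, and are permuted cyclically.

Choose closed disks $\Delta_j\subset A_j$ about $a_j$, round in the above coordinates, such that $F_0$ maps each into the interior of the next. Put
$$Y_0=\{{\bf g}_{F_0}\ge1\}\ \cup\ \bigcup\Delta_j\ \cup\ \text{(the spokes)},\qquad Y_d=F_0^{-d}(Y_0).$$
Then $Y_d\subset Y_{d+1}$, and the orbit of $-a$ avoids these sets. The components of $\C\ssm Y_d$ are the \df{pieces} of depth $d$. They are Jordan domains. For $d=0$ this holds because each $\Delta_j$ is joined to the outer equipotential by at least two disjoint spokes, and the general case follows by taking preimages.

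By (S) and its analogue for internal rays \cite[\S3]{W}, the set $Y_0\cup\{v'\}$ moves holomorphically over a disk $V$ about $F_0$. On $Y_0$ the motion preserves the B\"ottcher coordinates and commutes with the dynamics. Call $F\in X\cap V$ \df{regular} if its free critical orbit avoids $Y_0(F)$. A map in $X\cap V$ which is not regular is a Misiurewicz map, so there are only countably many of these. Near a regular map, each $Y_d$ also moves holomorphically, by pulling back. Write $P_d[t]$ for the piece of depth $d$ which the dynamic ray of angle $t$ enters. It is defined for every $t=3^j\theta$.

\begin{lem}[\bf The Angle Locates the Critical Orbit]\label{L-angle}
Suppose that $Y_d$ moves holomorphically in this way over an open set $V'\subset V$. Then $F^j(-a)\in\overline{P_d[3^j\theta]}$ for every $F\in X\cap V'$ and every $j\ge1$.
\end{lem}

\begin{proof}
Fix $j$, and approximate $F$ by maps $F'\in N_\epsilon$ with $\epsilon\to0$. By (\ref{E-orbit}), the point $(F')^j(-a)$ has small potential, and lies on a ray whose angle is close to $3^j\theta$. This is none of the finitely many rays in $Y_d(F')$. So it enters $P_d[3^j\theta]$ and stays there. Now pass to the limit.
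\end{proof}

A \df{nest} is a decreasing sequence of pieces, one of each depth, and its \df{end} is the intersection of their closures. A regular map sends nests to nests. Its \df{critical nest} consists of the pieces containing $-a$.

\begin{rem}[\bf Thickening]\label{R-thick}
We use the following standard construction (compare \cite{M4} and \cite{R}). {\sf Let $F$ be regular, and let $P'\subset P$ be pieces with $F^s(P')=P$, where $s\ge1$. Then there are Jordan domains $W'\Subset W$, containing $\overline{P'}$ and $\overline P$ respectively, such that $F^s:W'\to W$ is proper, of the same degree as $F^s:P'\to P$.}

Indeed, the inverse branch of $F^{p\ell}$ which preserves a spoke contracts it towards its landing point, so it is linearizable near any compact part of the spoke. Metric neighborhoods in the linearizing coordinate give arbitrarily thin tubes about the spokes, each of which pulls back to a relatively compact subset of the preceding one. Enlarge each piece of depth zero by the tubes along its boundary, and by still thinner collars along its equipotentials. Then pull back. The boundaries of nested pieces of depths one and zero can touch only along spokes, so the enlarged pieces are compactly nested. Finally, fill any holes and smooth the boundary of $W$.
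\end{rem}

We need two theorems of Kozlovski and van Strien \cite[Thms.~1.1 and 1.3]{KS}.
\begin{itemize}
\item[{\bf(KS)}] Suppose that a polynomial has no indifferent cycle and is finitely renormalizable, meaning that the periods of its renormalizations are bounded. Then each point of its Julia set lies in arbitrarily small puzzle pieces, whose boundaries meet the Julia set only in eventually periodic points. Furthermore, any polynomial topologically conjugate to it is quasiconformally conjugate to it.
\end{itemize}

\begin{lem}\label{L-shrink}
If $F$ is regular and its critical nest is not periodic, then $F$ satisfies the hypotheses of {\rm(KS)}, and the largest diameter of a piece of depth $d$ tends to zero.
\end{lem}

\begin{proof}
The orbit of a periodic nest does not contain the critical nest. So the return map on its deep pieces is univalent. By Remark~\ref{R-thick} and the Schwarz Lemma, its end is a single repelling periodic point. It follows that the end of every eventually periodic nest is a point.

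A point lies in at most two ends, so a nest whose end contains an eventually periodic point is eventually periodic. Every unmarked periodic point lies in some end, and hence is repelling.

The small filled Julia set of a renormalization about $-a$ is a periodic continuum. It cannot lie in every piece of the critical nest, so it meets some $Y_d$. Being closed and periodic, it then contains a marked point or the landing point of a spoke. These points have periods $p$ and $p\ell$, and this bounds the period of the renormalization. Renormalizations about $a$ have period at most $p$. Thus (KS) applies.

Every bounded Fatou component now belongs to the marked basin, so every end is a continuum in the Julia set. If an end had more than one point, then by (KS) it would contain an eventually periodic point. By the first two paragraphs it would then be a single point. So all ends are points. Since there are finitely many pieces of each depth, the diameters tend to zero uniformly.
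\end{proof}

\begin{lem}\label{L-rigid}
If the critical nest of $F_0$ is not periodic, then $X=\{F_0\}$.
\end{lem}

\begin{proof}
Otherwise $X\cap V$ is uncountable, and contains a regular map $F_1$ which is not affinely conjugate to $F_0$. We construct homeomorphisms $h_d,h_d'$ of the plane with
$$F_1\circ h_d'=h_d\circ F_0,\qquad h_d'=h_d\ \text{ on } Y_d(F_0),\qquad h_d(Y_d(F_0))=Y_d(F_1),$$
which preserve the B\"ottcher coordinate at potentials $\ge3^{-d}$. For $d=0$, extend the motion of $Y_0\cup\{v'\}$ to a motion of the plane. It follows both critical values, so it lifts. By continuity the lift agrees with the original motion on $Y_0$.

Given $h_d$ and $h_d'$, the map $h_d'$ carries $Y_{d+1}(F_0)$ to $Y_{d+1}(F_1)$, and preserves the B\"ottcher coordinate at potentials $\ge3^{-d-1}$. So it matches the two pieces $P_{d+1}[3\theta]$. By Lemma~\ref{L-angle}, these contain the respective values $v'$. Alter $h_d'$ inside this piece to get a map $h_{d+1}$ which sends $v'$ to $v'$. By Alexander's trick in each piece of depth $d$, the maps $h_d$ and $h_{d+1}$ are isotopic relative to $Y_d\cup\{v'\}$. Lift this isotopy, starting at $h_d'$. The lift is constant on $Y_{d+1}$, and ends at the required map $h_{d+1}'$.

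These homeomorphisms match the nests of the two maps, respecting the dynamics and the critical nest. So Lemma~\ref{L-shrink} applies to $F_1$ as well. Hence $h_d$ and $h_d^{-1}$ converge uniformly, and the limit is a topological conjugacy. By (KS), the maps $F_0$ and $F_1$ are quasiconformally conjugate.

Multiplying the Beltrami coefficient of this conjugacy by a complex parameter, we get a holomorphic disk in $\cC_p$ through $F_0$ and through an affine conjugate of $F_1$. It is not constant, so its image is open in $\cS_p$. This contradicts $F_0\in\partial\cE$.
\end{proof}

\section{The Renormalizable Case}\label{s-renorm}

We keep the notation of Section~\ref{s-puzzle}, and suppose that the critical nest of $F_0$ has exact period $s$.

\begin{lem}\label{L-ql}
After shrinking $V$, there is an analytic family of quadratic-like maps $\cQ_F=F^s:W_F'\to W$ over $V$, with critical value $v'$, such that $\cQ_F$ has connected Julia set for every $F\in X\cap V$.
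\end{lem}

\begin{proof}
For $F_0$, let $P$ and $P'$ be the pieces of depths $d$ and $d+s$ containing $v'$. If $d$ is large, then $F_0^s:P'\to P$ has degree two. Thicken it as in Remark~\ref{R-thick}. The resulting quadratic-like map persists for $F$ near $F_0$, and $\overline{P'(F)}\subset W_F'$.

All the points $F_0^{js}(v')$ lie in $P'$. So $P'=P_{d+s}[3^{js+1}\theta]$ for every $j\ge0$, by Lemma~\ref{L-angle}. By the same lemma, $F^{js}(v')\in\overline{P'(F)}$ for all $j\ge0$ and all $F\in X\cap V$.
\end{proof}

Let $M_V$ be the set of $F\in V$ for which $\cQ_F$ has connected Julia set. It is closed in $V$, and is a proper subset since $V$ meets $\cE$. We use the following known results.

\begin{itemize}
\item[{\bf(DH)}] The straightening map $\chi:M_V\to\M$ is continuous, and each set $\chi^{-1}(c)$ is discrete. (See \cite[Chapters II and IV]{DH2}.)
\item[{\bf(Y)}] For each hyperbolic component $H$ of $\M$ there is a continuous retraction $\pi_H:\M\to\overline H$. It collapses each limb of $H$ to its point of attachment, and the part of $\M$ outside the wake of $H$ to the root. If $c\in\overline H$ is not parabolic, then $\pi_H^{-1}(c)=\{c\}$. (See \cite{Hu} and \cite{S2}.) Rays of periodic angle suffice to define fibers \cite[\S7]{S2}, so two points with the same image under every $\pi_H$ lie in the same fiber.
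\end{itemize}

Since maps in $X$ have no unmarked attracting cycle, $\chi(X\cap V)$ meets no hyperbolic component. Therefore
\begin{equation}\label{E-pi}
\begin{array}{c}\text{for any } Z\subset X\cap V,\text{ the set }\pi_H\chi(Z)\text{ lies in }\partial H,\\ \text{and its non-parabolic points lie in }\chi(Z).\end{array}
\end{equation}

In $\M$, a pair of rays with a common landing point separates the plane. In a curve of high genus with many punctures it need not separate. The next lemma replaces this global separation by a local one.

\begin{lem}\label{L-count}
For each hyperbolic component $H$ of $\M$, the set $\chi(X\cap V)\cap\partial H$ is countable.
\end{lem}

\begin{proof}
Suppose not. Then for uncountably many $F\in X\cap V$, the value $\chi(F)$ is a non-parabolic point of $\partial H$, so that $\cQ_F$ has an indifferent, non-parabolic cycle with the period of $H$. Its multiplier $\lambda$ extends holomorphically near $F$. It is not constant, since maps in $\cE$ have no indifferent cycles. Non-constant multipliers have only countably many critical points in all. So we can choose such a map $F_1$ at which $\lambda$ is a local coordinate. Put $c_1=\chi(F_1)$.

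Take a small disk $D$ about $F_1$, round in the coordinate $\lambda$, with $\overline D\subset V$ and $X\not\subset\overline D$. We may assume that all other cycles of $\cQ_F$ of the same period are repelling on $\overline D$. By (DH), we may also assume that $\chi\ne c_1$ on $M_V\cap\partial D$.

Let $I\subset D$ be a short closed arc of $\{|\lambda|=1\}$, with $F_1$ in its interior and with parabolic endpoints. Choose it so that our given ray lands at neither endpoint. By Theorem~\ref{T-para}, some parameter ray lands at each endpoint. Follow these two rays outward until they first meet $\partial D$; they run in $\{|\lambda|>1\}$. Join the two endpoints by a chord in $\{|\lambda|<1\}$. The result is a crosscut of $D$ which is disjoint from $N_\epsilon$ for small $\epsilon$. Let $O$ be the side containing $F_1$. The crosscut crosses the circle $|\lambda|=1$ exactly at the endpoints of $I$, so
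$$\overline O\cap\{|\lambda|=1\}=I .$$

The connected open set $N_\epsilon$ contains a path from a point very near $F_1$ to a point outside $\overline D$. Until it first meets $\partial D$, this path stays in $O$. Taking a Hausdorff limit as $\epsilon\to0$, we obtain a continuum $Z\subset X\cap\overline O$ which contains $F_1$ and some point $F_I\in\partial D$.

Consider the continuum $\pi_H\chi(Z)\subset\partial H$. It contains $c_1$, so its non-parabolic points are dense in it. By (\ref{E-pi}), each of them equals $\chi(F)$ for some $F\in Z$. Such an $F$ has $|\lambda(F)|=1$, and hence lies in $I$. It follows that $\pi_H\chi(F_I)$ belongs to the compact set $\chi(I\cap M_V)$.

Now shrink $I$ to $F_1$. The points $F_I$ accumulate at some $F\in M_V\cap\partial D$ with $\pi_H\chi(F)=c_1$. By (Y), $\chi(F)=c_1$. This contradicts the choice of $D$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T-land}]
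Suppose that $X$ has more than one point, and let $F_0\in X$. We must show that $F_0$ is exceptional. By Lemma~\ref{L-rigid}, its critical nest is periodic, so the results of this section apply.

Choose a continuum $Z\subset X\cap V$ which properly contains $\{F_0\}$. For each $H$, the connected set $\pi_H\chi(Z)$ is countable, by (\ref{E-pi}) and Lemma~\ref{L-count}. So it is a point. By (Y), the set $\chi(Z)$ lies in the fiber of $\chi(F_0)$, and by (DH) it has more than one point. Thus this fiber is not trivial.

The last assertion of the theorem follows since every point of $\partial\cE$ lies in some impression.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{C-lc}]
If (a) holds, there are no exceptional maps. Then all impressions are points, which gives (b). If (b) holds, then $\partial\cC_p$ is a finite union of continuous images of a circle, so it is locally connected. A closed subset of a surface with locally connected boundary is locally connected, which gives (c).

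Now assume (c). We apply McMullen's universality theorem \cite{Mc} at a Misiurewicz map, where the free critical point is simple. It gives a topological embedding $\eta:\Delta\to\cS_p$, where $\Delta\supset\M$ is an open disk bounded by an equipotential, with the following properties. For $c\in\M$, the map $\eta(c)$ has a quadratic-like renormalization about $-a$ which is hybrid equivalent to $z^2+c$. Furthermore $\eta(\partial\M)\subset\partial\cC_p$.

We claim that every arc in $\eta^{-1}(\cC_p)$ with endpoints in $\M$ lies in $\M$. Otherwise some subarc is a crosscut of $\C\ssm\M$ with distinct endpoints. It cuts off a domain $\Omega\Subset\Delta$ with $\eta(\partial\Omega)\subset\cC_p$, corresponding to an open interval of external angles of $\M$. Choose a dyadic angle in this interval. Its ray lands at a point $c$ where no other ray lands (see \cite{S1}, \cite{S2}). By Lindel\"of's theorem, every path in $\C\ssm\M$ which lands at $c$ eventually lies in $\Omega$.

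The map $\eta(c)$ is critically finite, hence not exceptional. By Theorem~\ref{T-land}, some parameter ray of $\cS_p$ lands there. This ray must enter $\eta(\Omega)$, yet it cannot cross $\eta(\partial\Omega)$. This contradiction proves the claim.

By (c), nearby points of $\eta(\M)$ are joined by small arcs in $\cC_p$. By the claim, these arcs lie in $\eta(\M)$. Hence $\M$ is locally connected.
\end{proof}

\appendix
\section{Transversality}\label{a-trans}

The argument below uses Thurston's contraction principle for quadratic differentials, in the form developed by Epstein \cite{E} and Levin \cite{L}.

\begin{lem}\label{L-trans}
Let $\tau\mapsto F_\tau$ be a local parametrization of $\cS_p$, with $F_0$ as in Definition~{\rm\ref{D-para}}. If $r=1$, then $\partial_\tau F_\tau^k(z_0)\ne0$ at $\tau=0$. If $r>1$, then the multiplier $\rho(\tau)$ of the continued cycle of period $k$ satisfies $\rho'(0)\ne0$.
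\end{lem}

\begin{proof}
Write $F=F_0$, and use a dot for $\partial_\tau$ at $\tau=0$. The polynomial $\dot F$ has degree at most one. It is not zero, since $a\ne0$.

{\bf Step 1.} For a rational function $Q$ vanishing at infinity, put
$$F_*Q(z)=\sum_{F(y)=z}\frac{Q(y)}{F'(y)^2}.$$
This also vanishes at infinity. Define
$$Q_1=\sum_{j=1}^{p}\frac1{(F^{j-1})'(v)\,(z-a_j)},\qquad
Q_2=\sum_{j=0}^{k-1}\Big(\frac{\delta}{(z-z_j)^2}+\frac{c_j}{z-z_j}\Big).$$
If $r=1$, take $\delta=0$ and $c_j=1/(F^j)'(z_0)$. Then $Q_2$ and $F_*Q_2$ have the same principal parts along the parabolic cycle. If $r>1$, take $\delta=1$ and choose the $c_j$ so that the same is true. This asks that each $c_{j+1}-c_j/F'(z_j)$ take a prescribed value, which is possible since $\rho(0)\ne1$. For every $Q$ in the span of $Q_1$ and $Q_2$, all poles away from the critical values cancel, and
$$Q-F_*Q=\frac{\alpha}{z-v}+\frac{\alpha'}{z-v'} .$$

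We claim that the linear map $Q\mapsto(\alpha,\alpha')$ is injective, and hence onto $\C^2$. Suppose that $F_*Q=Q$. Let $\Delta$ be a large disk, so that $F^{-1}(\Delta)\Subset\Delta$. Let $T$ be the union of the disks of radius $\epsilon|(F^j)'(z_0)|$ about the points $z_j$. The set $T\ssm F^{-1}(T)$ has area $O(\epsilon^3)$, and $|Q|=O(\epsilon^{-2})$ on it. Therefore
$$\int_{\Delta\ssm T}|Q|=\int_{\Delta\ssm T}|F_*Q|\le\int_{F^{-1}(\Delta\ssm T)}|Q|\le\int_{F^{-1}(\Delta)\ssm T}|Q|+O(\epsilon).$$
Letting $\epsilon\to0$, we see that $Q$ vanishes on $\Delta\ssm F^{-1}(\Delta)$. So $Q=0$.

{\bf Step 2.} Suppose that the lemma is false. Then there is a polynomial $u$ such that
\begin{equation}\label{E-cob}
\dot F=u\circ F-F'u
\end{equation}
holds at $-a$, at the marked points and at the $z_j$, and such that for $r>1$ the derivative of (\ref{E-cob}) also holds at the $z_j$. Indeed, prescribe $u(v')=\dot F(-a)$ and $u(a_j)=\dot a_j$. If $r=1$, prescribe $u(z_j)=\partial_\tau F_\tau^j(z_0)$, which is consistent around the cycle by assumption. If $r>1$, prescribe
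$$u(z_j)=\dot z_j,\qquad u'(z_{j+1})-u'(z_j)=\partial_\tau\log F_\tau'\big(z_j(\tau)\big),$$
which is consistent since $\rho'(0)=0$.

The function $\xi=(u\circ F-\dot F)/F'$ is a polynomial, since its numerator vanishes at $\pm a$. It agrees with $u$ at each pole of $Q$, to the order of that pole. At $a$ this holds because $\xi(a)=-\dot F'(a)/F''(a)=\dot a$, and elsewhere it follows from (\ref{E-cob}). Also $Q\dot F/F'=O(z^{-2})$ at infinity. Integrating over a large circle and changing variables, we get
$$\oint Qu\,dz=\oint Q\,\xi\,dz=\oint Q\,\frac{u\circ F}{F'}\,dz=\oint(F_*Q)\,u\,dz .$$
Thus $\alpha u(v)+\alpha'u(v')=0$ for all $(\alpha,\alpha')$. Hence $\dot F(a)=u(v)=0$ and $\dot F(-a)=u(v')=0$. So $\dot F=0$, a contradiction.
\end{proof}

\end{document}
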